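\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\CB}{\mathcal{CB}}
\newcommand{\MCB}{M_{\mathcal{CB}}A}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\row}{\mathrm{row}}
\newcommand{\col}{\mathrm{col}}

\title[Transference characterizes amenability]{Fourier--Schur transference on non-commutative $L^p$-spaces characterizes amenability of discrete groups}
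\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a discrete group and let $1<p<\infty$, $p\neq 2$. If $G$ is amenable, a Fourier multiplier on $L^p(\cL G)$ is known to have the same completely bounded norm as the corresponding Schur multiplier on $\cS_p(\ell^2G)$. We prove the converse in a strong form: if $G$ is not amenable, the two norms are not even equivalent on finitely supported symbols. This was known for groups containing a non-abelian free group.

The characterization extends to locally compact groups with a compact conjugation-invariant neighbourhood of the identity. For discrete $G$ it also shows that Fourier and Schur multipliers can be intertwined by a completely isomorphic embedding only if $G$ is amenable.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the discrete groups whose Fourier multipliers on non-commutative $L^p$-spaces are controlled by their Schur multipliers.

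Let $G$ be a locally compact group with von Neumann algebra $\cL G$, and let $\MCB(G)$ be its space of completely bounded multipliers. A function $\phi\in\MCB(G)$ defines a Fourier multiplier $T^p_\phi:\lambda_g\mapsto\phi(g)\lambda_g$ on $L^p(\cL G)$ and a Schur multiplier $M^p_\phi:(A_{s,t})\mapsto(\phi(st^{-1})A_{s,t})$ on $\cS_p(L^2G)$. Caspers and de la Salle \cite{CasSal} proved that $\|M_\phi^p\|_{\CB}\leq\|T_\phi^p\|_{\CB}$ for every $G$. Their main theorem is that
\begin{equation}\label{eq=FS}
\|T_\phi^p\|_{\CB(L^p(\cL G))}=\|M_\phi^p\|_{\CB(\cS_p(L^2G))}\qquad\text{for all }\phi\in\MCB(G)
\end{equation}
when $G$ is amenable. The discrete case is due to Neuwirth and Ricard \cite{NeuRic}. For $p=2$, and by Bo\.zejko and Fendler \cite{BozFen84} for $p=1,\infty$, no assumption on $G$ is needed. We study whether amenability is necessary for the other exponents.

\begin{question}\label{Que}
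Let $1<p<\infty$, $p\neq2$. Does \eqref{eq=FS} imply that $G$ is amenable?
\end{question}

Some evidence was given in \cite[Theorem 2.1]{CasSal}: for discrete $G$ and even $p\geq 4$, the isometric embedding used to prove \eqref{eq=FS} exists only if $G$ is amenable. In the positive direction, a local version of \eqref{eq=FS}, with a constant depending on the support of $\phi$, holds beyond amenable groups \cite{PRS}.

The first counterexamples to \eqref{eq=FS} were found recently by Gonz\'alez-P\'erez, Parcet, P\'erez Garc\'ia and Wang \cite{GPPW}. Using martingale transforms on a tree, they showed that for $|z|=1$, $z\neq\pm1$, the symbol $g\mapsto z^{|g|}$ on a non-abelian free group gives a completely bounded Schur multiplier and an unbounded Fourier multiplier. They also treated $\mathrm{PGL}_2(\mathbb{Q}_q)$ and $\mathrm{PSL}_2(\mathbb R)$. Arhancet \cite{Arh} then estimated the ratio of the two norms on balls of free groups. Thus \eqref{eq=FS} fails for discrete groups with a non-abelian free subgroup. For the remaining non-amenable discrete groups, Question \ref{Que} is stated as an open problem in \cite{GPPW}.

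We answer Question \ref{Que} affirmatively for all discrete groups and all $p\neq 2$, even when \eqref{eq=FS} is only assumed up to a constant (Theorem \ref{thm=characterization}). The same holds for [IN]-groups, the locally compact groups having a compact conjugation-invariant neighbourhood of the identity. The main work is Theorem \ref{thm=gap}. Given such a non-amenable group, $p>2$ and $k\geq1$, it produces a symbol $\phi$ with
\[
\|T_\phi^p\|_{\CB}\geq c_p\,k^{\frac12-\frac1p}\,\|M_\phi^p\|_{\CB}>0,
\]
where $c_p>0$ depends only on $p$.

Let us describe the proof for a discrete group. We first construct a finite set $W$ of products of $k$ letters. In the group von Neumann algebra, such a product can be cut at $k$ places, and every cut contributes to the fourth moment of a suitable sum over $W$. In a finite matrix, non-amenability allows each entry to contribute through essentially one cut only (Theorem \ref{thm=sparse}). To see this, we assign each edge of a Cayley graph to one of its ends so that every vertex receives few edges. This device is classical in the theory of Littlewood functions, see \cite{BozFen91,Pis95}, and cutting words is familiar from Haagerup-type inequalities \cite{Buc,KemSpe}. Without free subgroups, the difficulty is to find alphabets that have both a small spectral radius and few short relations. We obtain them by a random construction (Lemma \ref{lem=letters}).

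We then turn this gap into a multiplier. It is supported on many translates $a_iWb_j$, and its values form Hadamard-type matrices in $(i,j)$. The estimate needed for generic $a_i,b_j$ is isolated in Theorem \ref{thm=generic} and used as a black box. It rests on Pisier's inequality for $p$-orthogonal sums \cite{Pis00}, with elements chosen inductively as for the $\Lambda(p)$-sets of \cite{Har}. Amenability has lately also been characterized by unitarizability \cite{OAI} and by automatic complete boundedness of multipliers of the Fourier algebra \cite{DTZ}. We do not use these results.

Two limitations should be stated. We do not settle Question \ref{Que} for locally compact groups outside the class [IN]. Also, our lower bound uses matrix coefficients and our symbols depend on the range of $p$. So we do not obtain, in every non-amenable group, a single symbol with all the properties of the free group examples of \cite{GPPW}.

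The paper is organized as follows. Section \ref{Sect=characterization} states the characterization and derives it from Theorem \ref{thm=gap}. Section \ref{Sect=preliminaries} contains notation and the results we quote. The set $W$ is constructed in Section \ref{Sect=sparse} and the multiplier in Section \ref{Sect=nonamenable}. Section \ref{Sect=generic} proves the estimate on generic translates.

\section{Characterizing amenability by comparing Schur and Fourier multipliers}\label{Sect=characterization}

In this section we state the main result and reduce it to Theorem \ref{thm=gap}. For discrete $G$, the multipliers of an arbitrary bounded symbol are defined on finitely supported elements, and their norms may be infinite.

\begin{thm}\label{thm=characterization}
Let $G$ be an [IN]-group, for instance a discrete group, and let $1<p<\infty$, $p\neq2$. The following are equivalent.
\begin{enumerate}[(i)]
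\item $G$ is amenable.
\item $\|T_\phi^p\|_{\CB}=\|M_\phi^p\|_{\CB}$ for all $\phi\in\MCB(G)$.
\item There is $C$ such that $\|T_\phi^p\|_{\CB}\leq C\|M_\phi^p\|_{\CB}$ for all $\phi\in\MCB(G)$.
\end{enumerate}
If $G$ is discrete, they are also equivalent to each of the following.
\begin{enumerate}[(i)]
\setcounter{enumi}{3}
\item There is $C$ such that $\|T_\phi^p\|_{\CB}\leq C\|M_\phi^p\|_{\CB}$ for all finitely supported $\phi$.
\item If $\phi\in c_0(G)$ and $M_\phi^p$ is completely bounded, then so is $T_\phi^p$.
\item There are a Hilbert space $\cH$, an ultrafilter $\cU$ and a completely isomorphic embedding $j:L^p(\cL G)\to\prod_{\cU}\cS_p(\ell^2G\otimes\cH)$ such that $j\circ T_\phi^p=(\prod_{\cU}M_\phi^p\otimes\id)\circ j$ for all finitely supported $\phi$.
\end{enumerate}
\end{thm}

\begin{rem}
Compare (vi) with \cite[Theorem 2.1]{CasSal}, where $p\geq4$ is an even integer and $j$ is an isometry, not necessarily a complete one. Here $p\neq 2$ is arbitrary and any finite complete distortion is allowed.
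\end{rem}

\begin{proof}
That (i) implies (ii) is \cite[Theorem 4.2 and Corollary 5.3]{CasSal}, and (ii) implies (iii). Suppose that $G$ is not amenable. If $p>2$, Theorem \ref{thm=gap} shows that (iii) fails, and that (iv) fails when $G$ is discrete. The case $p<2$ follows, because the adjoints of $T^p_\phi$ and $M^p_\phi$ are the multipliers with symbol $\overline\phi$ at the conjugate exponent.

Let $G$ be discrete. Then (i) implies (iv) and (v) by \cite[Theorem 2.7]{NeuRic}, and (vi) by \cite[Theorem 5.2]{CasSal}. It remains to see that each of (v) and (vi) implies (iv). For (vi), the intertwining relation gives (iv) with $C=\|j\|_{\CB}\|j^{-1}\|_{\CB}$. For (v), the functions $\phi\in c_0(G)$ with $\|M_\phi^p\|_{\CB}<\infty$ form a Banach space for this norm, which dominates $\|\phi\|_\infty$. The map $\phi\mapsto T_\phi^p$ from this space to $\CB(L^p(\cL G))$ has closed graph, so it is bounded.
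\end{proof}

\section{Preliminaries}\label{Sect=preliminaries}

We set up the notation for matrices, quote two inequalities, and relate [IN]-groups to discrete groups.

\subsection{General notation}
For $p\geq2$ we put $\theta_p=\frac12-\frac1p$. The letter $\Gamma$ always denotes a discrete group, $e$ its identity and $\lambda$ its left regular representation. As in \cite{CasSal}, the completely bounded norm of a map $u$ on a non-commutative $L^p$-space is $\sup_n\|\id_{\cS_p^n}\otimes u\|$. We write $e_{i,j}$ for matrix units, and $\mathbf 1$ for a square matrix with all entries equal to $1$.

\subsection{Matrices}
A \emph{matrix over $\Gamma$} is a finitely supported family $A=(A_{s,t})_{s,t\in\Gamma}$ in $B(\cH)$, for some finite-dimensional $\cH$. Its norm in $\cS_p(\ell^2\Gamma\otimes\cH)$ is written $\|A\|_p$. Such matrices suffice to compute $\|M_\phi^p\|_{\CB}$ for $p<\infty$.

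We say that $A$ is \emph{carried by} $E\subset\Gamma$ if $A_{s,t}=0$ whenever $st^{-1}\notin E$. In that case $A^*$ is carried by $E^{-1}$, $\lambda_aA\lambda_b$ is carried by $aEb$, and $\Tr A=0$ if $e\notin E$. If $A'$ is carried by $E'$, then $AA'$ is carried by $EE'$. We write $\diag(A)$ for the part of $A$ carried by $\{e\}$. When $p\geq2$ is fixed, we set
\[
\row(A)=\|\diag(AA^*)\|_{p/2}^{1/2},\qquad \col(A)=\|\diag(A^*A)\|_{p/2}^{1/2}.
\]
Thus $\row(A)^p$ is the sum of the $p$-th powers of the $\cS_p$-norms of the rows of $A$, and similarly for columns.

\begin{lemma}\label{lem=rectangles}
Let $2\leq p<\infty$, and let $R_\alpha=E_\alpha\times E'_\alpha$ be pairwise disjoint subsets of $\Gamma\times\Gamma$. Then $\sum_\alpha\|A|_{R_\alpha}\|_p^p\leq\|A\|_p^p$ for every matrix $A$.
\end{lemma}
\begin{proof}
The map $A\mapsto(A|_{R_\alpha})_\alpha$ is a contraction from $\cS_2$ to $\ell^2(\cS_2)$ by disjointness. It is a contraction from $\cS_\infty$ to $\ell^\infty(\cS_\infty)$ because each $A|_{R_\alpha}$ is a corner of $A$. Now interpolate.
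\end{proof}

\subsection{Two inequalities}
The first is due to Pisier \cite{Pis00}. Let $p=2n\geq4$ be an even integer. A finite family of matrices $(X_i)$ is \emph{$p$-orthogonal} if $\Tr(X_{i_1}^*X_{i_2}\cdots X_{i_{p-1}}^*X_{i_p})=0$ whenever $i_1,\dots,i_p$ are distinct. There is $\kappa_p\geq1$, depending only on $p$, such that every such family satisfies
\begin{equation}\label{eq=Pisier}
\Big\|\sum_iX_i\Big\|_p\leq\kappa_p\max\Big\{\Big\|\sum_iX_i^*X_i\Big\|_n^{1/2},\Big\|\sum_iX_iX_i^*\Big\|_n^{1/2}\Big\}.
\end{equation}

The second is due to Kemp and Speicher \cite[Corollary 1.4]{KemSpe}. There is an absolute constant $C_0\geq1$ with the following property. If $f$ is a function on a finitely generated non-abelian free group, supported on words of length $k\geq1$ in the generators (without inverses), then
\begin{equation}\label{eq=KS}
\|\lambda(f)\|\leq C_0\sqrt k\,\|f\|_2 .
\end{equation}

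\subsection{[IN]-groups}
We use the classical fact that a locally compact group whose conjugacy classes are relatively compact is amenable, see \cite{Pal}. For discrete $G$, the next lemma is trivial with $H=\{e\}$ and $P=1$, and we always make this choice.

\begin{lemma}\label{lem=IN}
Let $G$ be a non-amenable [IN]-group. Then $G$ is unimodular. There are an open normal subgroup $H$ with $\Gamma=G/H$ non-amenable, and a non-zero central projection $P\in\cL G$ of finite trace, with the following property. If $\psi:\Gamma\to\C$ is finitely supported and $\phi$ is its lift to $G$, then $\phi\in\MCB(G)$ and, for $1\le p<\infty$,
\[
\|M_\phi^p\|_{\CB}\leq\|M_\psi^p\|_{\CB},\qquad T_\phi^p(\lambda_gP)=\phi(g)\lambda_gP\quad(g\in G).
\]
\end{lemma}
\begin{proof}
Let $U=U^{-1}$ be a compact invariant neighbourhood of the identity. Its existence forces unimodularity. The subgroup $H=\bigcup_nU^n$ is open and normal, and its conjugacy classes are relatively compact. So $H$ is amenable and $G/H$ is not.

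The operator $\lambda(1_U)$ is non-zero, self-adjoint and central in $\cL G$, and it belongs to $\lambda(H)''\cap L^2(\cL G)$. Let $P$ be the spectral projection of $|\lambda(1_U)|$ for $[\delta,\infty)$, with $\delta>0$ small enough that $P\neq0$. It has finite trace.

The function $\phi$ is a coefficient of a unitary representation, so it is in $\MCB(G)$. Decomposing $G$ into cosets identifies $L^2G$ with $\ell^2\Gamma\otimes L^2H$, and $M_\phi^p$ with $M_\psi^p\otimes\id$. By normality, $T_\phi^\infty$ is multiplication by $\phi(g)$ on $\lambda_g\lambda(H)''$. It agrees with $T_\phi^p$ on $\cL G\cap L^p(\cL G)$.
\end{proof}

\section{Sparse sets}\label{Sect=sparse}

This section constructs the set $W$. We prove an upper bound for matrices carried by $W$ (Theorem \ref{thm=sparse}) and a lower bound for a sum over $W$ (Lemma \ref{lem=lower}). Only the second involves a power of $k$.

Fix $k\geq1$. Given a finite set $I$ of \emph{letters}, a \emph{word} is an element $w=(w_1,\dots,w_k)$ of $I^k$. For a family $(\sigma_{l,i})_{1\leq l\leq k,\,i\in I}$ in a group, we write $\sigma(w)=\sigma_{1,w_1}\cdots\sigma_{k,w_k}$.

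\begin{thm}\label{thm=sparse}
Let $\Gamma$ be non-amenable, $k\geq1$, and $p=2n\geq4$ an even integer. There are a set $I$ with $d\geq4$ elements, a family $(\sigma_{l,i})$ in $\Gamma$ and a set $\cW\subset I^k$ with $|\cW|\geq\frac{15}{16}d^k$, such that $w\mapsto\sigma(w)$ is injective on $\cW$ and every matrix $A$ carried by $W=\sigma(\cW)$ satisfies
\begin{equation}\label{eq=sparse}
\|A\|_p\leq2\,|W|^{\theta_p}\Big(\sum_{s,t}\|A_{s,t}\|_p^p\Big)^{1/p}.
\end{equation}
\end{thm}

We first choose the letters. A $p$-tuple of words $(w^1,\dots,w^p)$ is a \emph{relation} if
\[
\sigma(w^1)\sigma(w^2)^{-1}\cdots\sigma(w^{p-1})\sigma(w^p)^{-1}=e.
\]
A $p$-tuple of words is \emph{exceptional} if, for some $l$, some letter occurs exactly once in the list $w^1_l,\dots,w^p_l$.

\begin{lemma}\label{lem=letters}
Let $\Gamma,k,p=2n$ be as above and let $0<\epsilon<1$. There are a set $I$ with $d\geq1/\epsilon$ elements, a family $(\sigma_{l,i})$ in $\Gamma$ and $\cW\subset I^k$ with $|\cW|\geq\frac{15}{16}d^k$, such that:
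\begin{enumerate}[(i)]
\item $\|\sum_{i\in I}\lambda(\sigma_{l,i})\|\leq\epsilon d$ for every $l$;
\item $w\mapsto\sigma(w)$ is injective on $I^k$;
\item for every $w\in\cW$ and $1\leq h\leq p$, at most $\epsilon d^{k(n-1)}$ exceptional relations have $w^h=w$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\beta$ be the number of partitions of $\{1,\dots,p\}$ and put $\eta=\epsilon/(128n\beta^{2k})$. By Kesten's criterion \cite{Kes} and by taking convolution powers, there is a finitely supported probability measure $\mu$ on $\Gamma$ with $\|\lambda(\mu)\|\leq\eta$. In particular $\mu(t)\leq\eta$ for all $t$.

Let $I=\{1,\dots,R\}^2$, so that $d=R^2$, and let $X\subset\Gamma$ be finite. We first choose $R$ large and then $|X|$ large. Take independent random elements $t_{l,y,z}$ with law $\mu$, and $f_{l,y}$, $f'_{l,z}$ uniform in $X$, for $l\leq k$ and $y,z\leq R$. Set
\[
\sigma_{l,(y,z)}=f_{l,y}\,t_{l,y,z}\,f'_{l,z}.
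\]

The sum in (i) is the product of the row $(\lambda(f_{l,y}))_y$, the matrix $(\lambda(t_{l,y,z}))_{y,z}$ and the column $(\lambda(f'_{l,z}))_z$. The row and the column have norm $\sqrt R$. The matrix equals
\[
\mathbf 1\otimes\lambda(\mu)+\sum_{t\in\mathrm{supp}\,\mu}Z_{l,t}\otimes\lambda_t,\qquad Z_{l,t}=\big(1_{\{t_{l,y,z}=t\}}-\mu(t)\big)_{y,z}.
\]
The entries of $Z_{l,t}$ are independent, centred and bounded by $1$. Hence $\mathbb E\|Z_{l,t}\|^4\leq\mathbb E\,\Tr\big((Z_{l,t}Z_{l,t}^*)^2\big)\leq2R^3$. For $R$ large, with probability at least $7/8$, the matrix therefore has norm at most $2\eta R$ for all $l$. This gives (i), whatever $X$ is. We also require $R^2\geq1/\epsilon$.

For (ii) and (iii) we use the following observation. Suppose that one of our independent variables occurs exactly once in a product of these variables and their inverses. Conditioning on the others shows that the product equals $e$ with probability at most the largest atom of that variable.

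If $w\neq w'$, some $f_{l,y}$ or $f'_{l,z}$ occurs exactly once in $\sigma(w)\sigma(w')^{-1}$. So (ii) holds with probability at least $7/8$ when $|X|$ is large.

Now consider an exceptional tuple. If some $f_{l,y}$ or $f'_{l,z}$ occurs exactly once in its product, it is a relation with probability at most $1/|X|$. Otherwise, for every $l$, the first coordinates of $w^1_l,\dots,w^p_l$ take at most $n$ values, and so do the second coordinates. There are at most $(\beta R^n)^{2k}=\beta^{2k}d^{kn}$ such tuples. Being exceptional, each involves some $t_{l,y,z}$ exactly once, so it is a relation with probability at most $\eta$. For $|X|$ large, the expected number of exceptional relations is thus at most $2\eta\beta^{2k}d^{kn}$.

By Markov's inequality, there is an outcome satisfying (i) and (ii) with at most $4\eta\beta^{2k}d^{kn}$ exceptional relations. Let $\cW$ be the set of words that satisfy the bound in (iii) for all $h$. Its complement has at most
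\[
2n\cdot\frac{4\eta\beta^{2k}d^{kn}}{\epsilon d^{k(n-1)}}=\frac{d^k}{16}
\]
elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm=sparse}]
Apply Lemma \ref{lem=letters} with some $\epsilon\leq1/4$, to be chosen in terms of $k$ and $p$ only. Let $A$ be carried by $W$ and let $S\subset\Gamma\times\Gamma$ be its support. Put $D=d^{k(n-1)}$.

\emph{Step 1: assigning edges to vertices.} Each $x=(s,t)\in S$ has a unique word $w=w(x)\in\cW$ with $\sigma(w)=st^{-1}$. Put $v_0=s$ and $v_l=\sigma_{l,w_l}^{-1}v_{l-1}$, so that $v_k=t$. We call $(v_{l-1},v_l,w_l)$ the \emph{$l$-th step} of $x$.

For fixed $l$, the set of $l$-th steps is the edge set of a finite bipartite multigraph on two copies of $\Gamma$, with left ends $v_{l-1}$ and right ends $v_l$. By Lemma \ref{lem=letters} (i), the number of edges between a finite set $E$ on the left and a finite set $E'$ on the right is at most
\[
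\Big\langle\sum_i\lambda(\sigma_{l,i})1_{E'},1_E\Big\rangle\leq\epsilon d\,\frac{|E|+|E'|}2 .
\]
So every non-empty finite subgraph has a vertex of degree at most $\epsilon d$. Remove such vertices one after the other, and assign to each the edges removed with it. Every edge is then assigned to one of its ends, and no vertex receives more than $\epsilon d$ edges.

Do this for each $l$. Let $L(x)\subset\{1,\dots,k\}$ be the set of those $l$ for which the $l$-th step of $x$ is assigned to its left end.

\emph{Step 2: cycles.} Take the indices $h=1,\dots,p$ modulo $p$. Call $2j-1$ and $2j$ \emph{column neighbours}, and call $2j$ and $2j+1$ \emph{row neighbours}. Since $p\geq4$, the two neighbours of an index are distinct. A \emph{cycle} is a tuple $(x_1,\dots,x_p)\in S^p$ in which $x_h,x_{h'}$ lie in the same row whenever $h,h'$ are row neighbours, and in the same column whenever they are column neighbours. The words of a cycle form a relation. A cycle is determined by its words together with any one of the $x_h$. By H\"older's inequality,
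\[
\|A\|_p^p=\sum_{\text{cycles}}\Tr(A_{x_1}A_{x_2}^*\cdots A_{x_{p-1}}A_{x_p}^*)\leq\sum_{\text{cycles}}\ \prod_{h=1}^p\|A_{x_h}\|_p .
\]
Let $\mathcal C$ be a class of cycles, all contained in $(S')^p$ for some $S'\subset S$. Let $K_h$ be the largest number of cycles in $\mathcal C$ with a prescribed $x_h$. A second use of H\"older's inequality gives
\begin{equation}\label{eq=class}
\sum_{\mathcal C}\prod_h\|A_{x_h}\|_p\leq\prod_h\Big(\sum_{\mathcal C}\|A_{x_h}\|_p^p\Big)^{1/p}\leq(K_1\cdots K_p)^{1/p}\sum_{x\in S'}\|A_x\|_p^p .
\end{equation}

The cycles whose words form an exceptional relation make up one class. For it, $K_h\leq\epsilon D$ for all $h$, by Lemma \ref{lem=letters} (iii).

We sort the other cycles by their \emph{type} $(\pi_1,\dots,\pi_k;L_1,\dots,L_p)$. Here $L_h=L(x_h)$, and $\pi_l$ is the partition of $\{1,\dots,p\}$ according to the value of the letter $w(x_h)_l$. The number $T$ of possible types depends only on $k$ and $p$. No $\pi_l$ has a singleton block, so each has at most $n$ blocks. Once $x_h$ is given, a cycle of a given type is determined by one letter for each block of each $\pi_l$ that does not contain $h$. Hence
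\begin{equation}\label{eq=count}
K_h\leq\prod_{l=1}^kd^{|\pi_l|-1}\leq D\qquad\text{for all }h.
\end{equation}

\emph{Step 3: most types are negligible.} Call a type \emph{regular} if
\begin{enumerate}[(a)]
\item every $\pi_l$ is a pairing, and
\item for all $l$ and $h'$, the block of $h'$ in $\pi_l$ contains the row neighbour of $h'$ if $l\in L_{h'}$, and the column neighbour of $h'$ if $l\notin L_{h'}$.
\end{enumerate}
We claim that a type which is not regular has $K_h\leq\epsilon D$ for at least one $h$.

If (a) fails, this follows from \eqref{eq=count} and $1/d\leq\epsilon$. Suppose that (b) fails for $l$ and $h'$, with $l\in L_{h'}$. Let $h$ be the row neighbour of $h'$, and prescribe $x_h$. Then the vertex $v_0$ of $x_{h'}$ is known. In the count leading to \eqref{eq=count}, begin with those letters of $x_{h'}$ that the type does not impose, in the order $1,\dots,k$. The $l$-th letter is among them, since $h$ and $h'$ lie in different blocks of $\pi_l$. When we reach it, $v_{l-1}$ is known, and the $l$-th step must be one of the edges assigned to $v_{l-1}$. This leaves at most $\epsilon d$ choices instead of $d$, so $K_h\leq\epsilon D$. If $l\notin L_{h'}$, use the column neighbour and the order $k,\dots,1$. This proves the claim.

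\emph{Step 4: regular types.} Consider a regular type and suppose that $l\in L_h$. Then $\pi_l$ pairs $h$ with its row neighbour $h'$. So $h'$ is not paired with its own column neighbour, and (b) gives $l\in L_{h'}$. The column neighbour $h''$ of $h$ is not paired with $h$, and (b) gives $l\in L_{h''}$. It follows that $L_1,\dots,L_p$ are all equal to one set $L$. By (a) and (b), $L$ determines the type.

For this type we apply \eqref{eq=class} with $S'=\{x\in S:L(x)=L\}$. These sets are disjoint for different $L$, so the regular types together contribute at most $D\sum_{x\in S}\|A_x\|_p^p$. Adding the other classes, we find
\[
\|A\|_p^p\leq(1+\epsilon+T\epsilon^{1/p})\,D\sum_{x\in S}\|A_x\|_p^p .
\]
Choose $\epsilon$ so that the bracket is at most $2$. Since $D^{1/p}=(d^k)^{\theta_p}\leq(\frac{16}{15}|W|)^{\theta_p}$, we obtain \eqref{eq=sparse}.
\end{proof}

The lower bound does not depend on the group. As in Fell's absorption principle, the coefficients remove all relations except the free ones. All traces in the next lemma are normalized.

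\begin{lemma}\label{lem=lower}
Let $|I|=d\geq4$, and let $\cW\subset I^k$ have $m\geq\frac{15}{16}d^k$ elements. There are unitary matrices $(c_w)_{w\in\cW}$ such that, for every von Neumann algebra $\cM$ with a normal faithful tracial state, every family of unitaries $(U_{l,i})$ in $\cM$ and every $2\leq p<\infty$,
\[
\Big\|\sum_{w\in\cW}c_w\otimes U(w)\Big\|_p\geq\frac{k^{\theta_p}\sqrt m}{8C_0^2}.
\]
\end{lemma}
\begin{proof}
Let $F$ be the free group on generators $s_{l,i}$. By residual finiteness, $F$ has a finite quotient in which every non-trivial element of length at most $6k$ survives. Let $c_w$ be the image of $s(w)$ in the regular representation of this quotient, and put $y=\sum_{w\in\cW}c_w\otimes U(w)$. For $j=1,2,3$, the moment $\|y\|_{2j}^{2j}$ is the number of tuples in $\cW^{2j}$ with $s(w^1)s(w^2)^{-1}\cdots s(w^{2j})^{-1}=e$ in $F$. It therefore equals the corresponding moment of $\sum_{w\in\cW}\lambda(s(w))$. With \eqref{eq=KS}, this gives
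\[
\|y\|_2^2=m,\qquad\|y\|_6^6\leq C_0^4k^2m^3 .
\]

For $1\leq l\leq k$, consider the quadruples of words $(ab,a'b,a'b',ab')$, where $a,a'\in I^l$ have different last letters and $b,b'\in I^{k-l}$. They all satisfy the above equation in $F$. There are $(1-1/d)d^{2k}$ of them, and at most $4\cdot d^{2k}/16$ contain a word outside $\cW$. Different values of $l$ give different quadruples, because $l$ is the last place where the first two words differ. Hence $\|y\|_4^4\geq km^2/2$.

Let $Y$ be a random variable distributed as $|y|^2/(km)$ in the state with density $|y|^2/m$. Then $\mathbb EY\geq1/2$ and $\mathbb EY^2\leq C_0^4$. By the Cauchy--Schwarz inequality, $\mathbb P(Y\geq1/4)\geq1/(16C_0^4)$. Therefore
\[
\|y\|_p^p=m(km)^{\frac p2-1}\,\mathbb EY^{\frac p2-1}\geq\frac{m^{p/2}(k/4)^{\frac p2-1}}{16C_0^4},
\]
and the lemma follows.
\end{proof}

\section{Non-amenable groups}\label{Sect=nonamenable}

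We now construct the multipliers. The only ingredient still missing is Theorem \ref{thm=generic}, whose proof is independent of this section.

\begin{thm}\label{thm=gap}
Let $G$ be a non-amenable [IN]-group, let $q$ be a positive multiple of $4$ and let $k\geq1$. There are an integer $N\geq 1$ and $\phi\in\MCB(G)$ such that, for all $2\leq p\leq q$,
\[
\|M_\phi^p\|_{\CB}\leq3\kappa_q^2\,N^{\theta_p},\qquad\|T_\phi^p\|_{\CB}\geq\frac{(kN)^{\theta_p}}{8C_0^2}.
\]
If $G$ is discrete, $\phi$ is finitely supported.
\end{thm}
\begin{proof}
Let $\Gamma=G/H$ and $P$ be as in Lemma \ref{lem=IN}. Apply Theorem \ref{thm=sparse} to $\Gamma$, $k$ and the exponent $q$. Put $m=|W|$ and fix a bijection $\ell:W\to\Z/m\Z$. Let $r$ be a large integer and $N=mr$, and identify $\{1,\dots,N\}$ with $\Z/m\Z\times\Z/r\Z$. For $g\in W$ define an $N\times N$ matrix $u_g$ by
\[
u_g\big((\alpha,\xi),(\alpha',\xi')\big)=\exp\Big(2\pi\mathrm i\Big(\frac{\ell(g)(\alpha+\alpha')}m+\frac{\xi\xi'}r\Big)\Big).
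\]
We need two properties of these matrices. First, orthogonality of characters gives
\begin{equation}\label{eq=orthogonal}
u_g^*u_{g'}=0\quad(g\neq g'),\qquad\sum_{g\in W}u_g^*u_g=mN\cdot\mathrm{Id}.
\end{equation}
Second, entrywise multiplication by $u_g$ has completely bounded norm at most $r^{\theta_q}$ on $\cS_q^N$. Indeed, its norm on $\cS_2^N$ is $1$. Up to phases depending only on the row or only on the column, $u_g$ is the inner product of a vector of norm $\sqrt r$ in $\C^r$, depending on $\xi$, with the basis vector $\delta_{\xi'}$. So the completely bounded norm on $\cS_\infty^N$ is at most $\sqrt r$, and we interpolate.

Let $a_1,\dots,a_N,b_1,\dots,b_N\in\Gamma$ be given by Theorem \ref{thm=generic} for $W$, $N$ and the exponent $q$. The products $a_igb_j$ with $g\in W$ are distinct, so we may define $\psi:\Gamma\to\C$ by
\[
\psi(a_igb_j)=u_g(i,j),
\]
and $\psi=0$ elsewhere. Let $\phi$ be the lift of $\psi$ to $G$.

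\emph{The Schur multiplier.} Let $A$ be a matrix over $\Gamma$ and $B=M_\psi(A)$. For $st^{-1}\in W$, let $A[s,t]=(A_{a_is,\,b_j^{-1}t})_{i,j}$. This is the restriction of $A$ to the rectangle $\{a_is\}_i\times\{b_j^{-1}t\}_j$. These rectangles are pairwise disjoint: a point of one of them determines the product $a_i(st^{-1})b_j$, hence $i$ and $j$, hence $s$ and $t$.

The matrix $\widetilde B$ of Theorem \ref{thm=generic} is carried by $W$, and $\widetilde B_{s,t}$ is the entrywise product of $u_{st^{-1}}$ and $A[s,t]$. By \eqref{eq=sparse} and Lemma \ref{lem=rectangles},
\[
\|\widetilde B\|_q\leq2m^{\theta_q}r^{\theta_q}\Big(\sum_{st^{-1}\in W}\|A[s,t]\|_q^q\Big)^{1/q}\leq2N^{\theta_q}\|A\|_q .
\]
Theorem \ref{thm=generic} now gives
\[
\|M_\psi^q\|_{\CB}\leq\big(2\kappa_q^2+C_q\sqrt m\,N^{-1/q}\big)N^{\theta_q}.
\]
We choose $r$ so large that the right side is at most $3\kappa_q^2N^{\theta_q}$. Since $\|M_\psi^2\|_{\CB}=1$, interpolation and Lemma \ref{lem=IN} give the asserted bound for $2\leq p\leq q$.

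\emph{The Fourier multiplier.} Give $\cM=P\cL G$ its normalized trace, which does not affect ratios of norms. Choose lifts $\tilde a_i,\tilde b_j,\tilde\sigma_{l,i}$ in $G$, and put $U_{l,i}=\lambda(\tilde\sigma_{l,i})P$. With $c_w$ as in Lemma \ref{lem=lower}, let
\[
x=\sum_{i,j}\sum_{w\in\cW}\overline{u_{\sigma(w)}(i,j)}\;e_{i,j}\otimes c_w\otimes\lambda\big(\tilde a_i\,\tilde\sigma(w)\,\tilde b_j\big)P .
\]
We use the usual trace on the first tensor factor and the normalized trace on the second. By Lemma \ref{lem=IN}, applying $\id\otimes T_\phi^p$ replaces all the scalar coefficients of $x$ by $1$.

Multiply on the left by the unitary $\sum_ie_{i,i}\otimes1\otimes\lambda(\tilde a_i)^*P$ and on the right by the unitary $\sum_je_{j,j}\otimes1\otimes\lambda(\tilde b_j)^*P$. This turns $x$ and $(\id\otimes T_\phi^p)x$ into
\[
\sum_{w\in\cW}\overline{u_{\sigma(w)}}\otimes c_w\otimes U(w)\qquad\text{and}\qquad\mathbf 1\otimes\sum_{w\in\cW}c_w\otimes U(w)
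\]
respectively. By \eqref{eq=orthogonal}, the first element is $\sqrt{mN}$ times a unitary, so $\|x\|_p=\sqrt{mN}\,N^{1/p}$. Since $\|\mathbf 1\|_p=N$, Lemma \ref{lem=lower} yields
\[
\|T_\phi^p\|_{\CB}\geq\frac{N\,k^{\theta_p}\sqrt m}{8C_0^2\sqrt{mN}\,N^{1/p}}=\frac{(kN)^{\theta_p}}{8C_0^2}.\qedhere
\]
\end{proof}

\section{Generic translates}\label{Sect=generic}

This section proves the estimate used above. It says that a matrix carried by generic translates $a_iWb_j$ is controlled by the block matrix in which $i$ indexes rows and $j$ indexes columns. What matters is that the error term is $o(N^{\theta_p})$, and that the constant in the main term does not depend on $W$.

\begin{thm}\label{thm=generic}
Let $\Gamma$ be non-amenable, let $W\subset\Gamma$ have $m\geq 1$ elements, let $p$ be a positive multiple of $4$ and let $N\geq1$. There are $a_1,\dots,a_N,b_1,\dots,b_N\in\Gamma$ such that:
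\begin{enumerate}[(i)]
\item the map $(i,g,j)\mapsto a_igb_j$ is injective on $\{1,\dots,N\}\times W\times\{1,\dots,N\}$;
\item if $\psi$ is supported on $\bigcup_{i,j}a_iWb_j$ with $|\psi|\leq1$, and $A$ is a matrix over $\Gamma$, then $B=M_\psi(A)$ satisfies
\[
\|B\|_p\leq\kappa_p^2\|\widetilde B\|_p+C_p\sqrt m\,N^{\frac12-\frac2p}\|A\|_p .
\]
\end{enumerate}
Here $C_p$ depends only on $p$, and $\widetilde B$ is the matrix carried by $W$ with entries $\widetilde B_{s,t}=(B_{a_is,\,b_j^{-1}t})_{i,j\leq N}$ for $st^{-1}\in W$.
\end{thm}

\begin{proof}
Write $p=2n$, so that $n$ is even, and put $\kappa=\kappa_p$.

\emph{Step 1: choice of the elements.} Let $Z$ be the normal subgroup of elements with finite conjugacy class. It is amenable, so it has infinite index. We use Neumann's lemma \cite{Neu}: a group is not a finite union of cosets of subgroups of infinite index.

Choose $b_1,\dots,b_N$ one after the other so that:
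\begin{enumerate}[(a)]
\item the finite set $\Omega=\bigcup_{j\neq j'}Wb_jb_{j'}^{-1}W^{-1}$ does not meet $Z$;
\item $e\notin(Wb_{j_1})^{-1}(Wb_{j_2})\cdots(Wb_{j_{p-1}})^{-1}(Wb_{j_p})$ for distinct $j_1,\dots,j_p$.
\end{enumerate}
This is possible because each new element only has to avoid finitely many cosets of $Z$ and finitely many points. By (a), the sets $Wb_j$ are pairwise disjoint. Let $V$ be their union.

Next choose $a_1,\dots,a_N$ one after the other so that:
\begin{enumerate}[(a)]
\setcounter{enumi}{2}
\item the sets $a_iV$ are pairwise disjoint;
\item $e\notin(a_{i_1}V)^{-1}(a_{i_2}V)\cdots(a_{i_{p-1}}V)^{-1}(a_{i_p}V)$ for distinct $i_1,\dots,i_p$;
\item $e\notin(a_{i_1}\Omega a_{i_1}^{-1})\cdots(a_{i_n}\Omega a_{i_n}^{-1})$ for distinct $i_1,\dots,i_n$.
\end{enumerate}
Conditions (c) and (d) exclude finitely many values of the new element $a$. Condition (e) excludes the solutions of finitely many equations $a\omega a^{-1}=\gamma$ with $\omega\in\Omega$. The solution set of such an equation is empty or a coset of the centralizer of $\omega$, which has infinite index by (a). So the choice is possible, and (i) holds.

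\emph{Step 2: matrices carried by $V$.} Such a matrix can be written uniquely as $X=\sum_jX_j\lambda_{b_j}$ with $X_j$ carried by $W$. Split each $X_j$ into $m$ matrices, each carried by a single element of $W$. We use $(\sum_gY_g)(\sum_gY_g)^*\leq m\sum_gY_gY_g^*$, and the fact that $YY^*$ and $Y^*Y$ are diagonal when $Y$ is carried by a single element. This gives
\begin{equation}\label{eq=diagonal}
\sum_jX_jX_j^*\leq m\,\diag(XX^*),\qquad\sum_j\lambda_{b_j}^*X_j^*X_j\lambda_{b_j}\leq m\,\diag(X^*X).
\end{equation}
By (b), the family $(X_j\lambda_{b_j})_j$ is $p$-orthogonal. So \eqref{eq=Pisier} and \eqref{eq=diagonal} give
\begin{equation}\label{eq=oneside}
\|X\|_p\leq\kappa\max\Big\{\Big\|\sum_jX_jX_j^*\Big\|_n^{1/2},\sqrt m\,\col(X)\Big\}\leq\kappa\sqrt m\max\{\row(X),\col(X)\}.
\end{equation}

\emph{Step 3: splitting $B$.} Assume that $\|A\|_p=1$. Let $B_i$ be the part of $B$ carried by $a_iV$, and write
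\[
B_i=\lambda_{a_i}\sum_jB_{ij}\lambda_{b_j}
\]
with $B_{ij}$ carried by $W$. Then $\widetilde B=\sum_{i,j}e_{i,j}\otimes B_{ij}$.

Since $|\psi|\leq1$, the $\cS_p$-norm of any part of a row or column of $B$ is at most that of the corresponding part of $A$. Parts of rows and of columns are rectangles. So Lemma \ref{lem=rectangles} and (c) give
\begin{equation}\label{eq=rowcol}
\row(B)\leq1,\quad\col(B)\leq1,\quad\sum_i\row(B_i)^p\leq1,\quad\sum_i\col(B_i)^p\leq1 .
\end{equation}
By (d), the family $(B_i)_i$ is $p$-orthogonal, and \eqref{eq=Pisier} gives
\begin{equation}\label{eq=twoterms}
\|B\|_p\leq\kappa\max\Big\{\Big\|\sum_iB_i^*B_i\Big\|_n^{1/2},\Big\|\sum_iB_iB_i^*\Big\|_n^{1/2}\Big\}.
\end{equation}

\emph{Step 4: the column term.} The matrix $X=\sum_ie_{i,1}\otimes\lambda_{a_i}^*B_i$ is carried by $V$, and $X_j=\sum_ie_{i,1}\otimes B_{ij}$. We have
\[
X^*X=e_{1,1}\otimes\sum_iB_i^*B_i,\qquad\sum_jX_jX_j^*=\widetilde B\widetilde B^*,\qquad\col(X)=\col(B).
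\]
So the first inequality in \eqref{eq=oneside} yields
\begin{equation}\label{eq=column}
\Big\|\sum_iB_i^*B_i\Big\|_n^{1/2}\leq\kappa\max\{\|\widetilde B\|_p,\sqrt m\}.
\end{equation}

\emph{Step 5: the row term.} Write $B_iB_i^*=E_i+F_i$, where
\[
E_i=\lambda_{a_i}\Big(\sum_jB_{ij}B_{ij}^*\Big)\lambda_{a_i}^*,\qquad F_i=\lambda_{a_i}\Big(\sum_{j\neq j'}B_{ij}\lambda_{b_jb_{j'}^{-1}}B_{ij'}^*\Big)\lambda_{a_i}^* .
\]
By \eqref{eq=diagonal}, $0\leq E_i\leq m\,\diag(B_iB_i^*)$. Hence $\|\sum_iE_i\|_n\leq m\,\row(B)^2\leq m$. Applying \eqref{eq=oneside} to $\lambda_{a_i}^*B_i$, we also get
\[
\|F_i\|_n\leq\|B_i\|_p^2+\|E_i\|_n\leq2\kappa^2m\max\{\row(B_i),\col(B_i)\}^2 .
\]
With \eqref{eq=rowcol}, this gives $\sum_i\|F_i\|_n^n\leq2(2\kappa^2m)^n$.

Each $F_i$ is self-adjoint and carried by $a_i\Omega a_i^{-1}$. Since $n$ is even,
\[
\Big\|\sum_iF_i\Big\|_n^n=\sum_{i_1,\dots,i_n}\Tr(F_{i_1}\cdots F_{i_n}).
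\]
By (e), the terms with distinct indices vanish. Every other term has modulus at most $\frac1n\sum_h\|F_{i_h}\|_n^n$. For given $h$ and $i$, at most $\binom n2N^{n-2}$ tuples have a repeated index and $i_h=i$. Therefore
\[
\Big\|\sum_iF_i\Big\|_n^n\leq\binom n2N^{n-2}\sum_i\|F_i\|_n^n\leq n^2(2\kappa^2m)^nN^{n-2}.
\]
We conclude that
\[
\Big\|\sum_iB_iB_i^*\Big\|_n\leq m+2n^{2/n}\kappa^2m\,N^{1-\frac4p}.
\]
Insert this bound and \eqref{eq=column} in \eqref{eq=twoterms}. Since $N^{\frac12-\frac2p}\geq1$, we obtain (ii).
\end{proof}

\end{document}
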